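\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\tU}{\widetilde U}
\newcommand{\tl}{\widetilde\lambda}
\newcommand{\tF}{\widetilde F}
\newcommand{\tJ}{\widetilde J}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Um}{U_{\mathrm{multi}}}
\newcommand{\Vm}{V_{\mathrm{multi}}}
\newcommand{\sv}{\mathsf v}
\newcommand{\su}{\mathsf u}
\DeclareMathOperator{\sgn}{sgn}

\title{Logarithmic Drift of Shocks and Decay Rate toward the Riemann Solution for Jin--Xin Relaxation Systems}
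\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a rarefaction wave drives the shocks of the other families a logarithmic distance away from their Rankine--Hugoniot positions. We consider the Jin--Xin relaxation of a strictly hyperbolic $n\times n$ system whose fields are genuinely nonlinear, or linearly degenerate with the usual structural condition. For small localized data and any pattern of shocks, rarefaction waves and contact waves, the solution converges uniformly to the composite wave at the rate $t^{-1/2}\ln^2t$, and the $L^1$ distance is $O(\ln t)$. The $j$-th shock is located at $\sigma_jt+\kappa_j\ln t+x_j+o(1)$, where $\kappa_j$ is computed from the Riemann solution alone and is in general nonzero. We also prove the logarithmic law, in time average, for the barotropic Navier--Stokes equations. Thus for integrable perturbations the shift in the Kang--Vasseur--Wang stability theorem is unbounded, and no constant can replace it.
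\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

We consider the Jin--Xin relaxation \cite{JX} of a system of $n$ conservation laws,
\begin{equation}\label{JX}
\begin{cases}u_t+v_x=0,\\ v_t+u_x=f(u)-v,\end{cases}
\qquad (t,x)\in\R_+\times\R,\quad u,v\in\R^n,
\end{equation}
with initial data
\begin{equation}\label{data}
(u,v)(0,x)=(u_0,v_0)(x)\to(u_\pm,f(u_\pm))\quad\text{as }x\to\pm\infty .
\end{equation}
The flux $f$ is smooth near a state $u_*$. The eigenvalues of $A(u)=f'(u)$ are real, distinct and sub-characteristic:
\begin{equation}\label{sub}
-1<\lambda_1(u)<\dots<\lambda_n(u)<1 .
\end{equation}
Let $l_i,r_i$ be dual bases of left and right eigenvectors. Each field is either genuinely nonlinear,
\begin{equation}\label{GN}
\nabla\lambda_i\cdot r_i=1,
\end{equation}
or linearly degenerate with
\begin{equation}\label{LD}
\nabla\lambda_i\cdot r_i=0,\qquad \nabla r_i\cdot r_i=0,\qquad \nabla l_i\cdot r_i=0 .
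\end{equation}
Condition \eqref{LD} says that $\lambda_i,r_i,l_i$ are constant on the lines $u+\R r_i(u)$. It is the structural condition used for contact waves in \cite{HPW}, and it holds for a polytropic gas in Lagrangian coordinates. We do not assume that an entropy exists.

Elimination of $v$ turns \eqref{JX} into
\begin{equation}\label{wave}
\cL(u):=u_{tt}+u_t+f(u)_x-u_{xx}=0 .
\end{equation}
Let $u^r(x/t)$ be Lax's solution of the Riemann problem for $u_t+f(u)_x=0$ with states $u_\pm$. One expects $u$ to approach the superposition of the corresponding shock profiles, rarefaction waves and viscous contact waves. We ask how fast this happens and where the shocks are.

For viscous conservation laws, Goodman \cite{Go} proved the stability of a weak shock. Liu \cite{Liu} showed that its limiting position is a constant determined by the initial mass. Szepessy and Zumbrun \cite{SZ} treated rarefaction waves of systems and found error waves of mass $O(\ln t)$. The stability of a shock together with a rarefaction wave was posed by Matsumura and Nishihara \cite{MN}. It was proved for the Navier--Stokes equations by Kang, Vasseur and Wang \cite{KVW,KVW2}, by the method of $a$-contraction; see \cite{KMV} for weak shocks of general viscous systems. In \cite{KVW,KVW2} the shock carries a shift $X(t)$ with $\dot X(t)\to0$, and it is left open whether $X(t)$ converges. Decay rates are recent. He, Huang, Liu and Xu \cite{HHLX} obtained $L^p$ rates for rarefaction waves of systems. Chen \cite{Chen} obtained the uniform rate $t^{-1/12}$ for $H^2$ perturbations of a rarefaction--contact--shock wave of the Navier--Stokes--Fourier equations.

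For the system \eqref{JX}, stability is known for a shock \cite{HLiu}, for a contact wave \cite{HPW}, and for shocks superposed with a contact wave \cite{Zheng}. Bianchini \cite{Bi} proved uniform $BV$ bounds and $L^1$ stability for small data. Our starting point is the work of He, Huang, Wang and Xu \cite{HHWX} on the scalar case. By an $L^1$ estimate and time-weighted energy estimates, they obtained the rate $t^{-1/2+\eta}$ toward a rarefaction wave and the rate $t^{-1/3+\eta}$ toward a rarefaction wave attached to a contact wave, for every $\eta>0$. Their data may be large, but there is only one family and no shock.

Here we treat every small Riemann problem for \eqref{JX}, with no relation imposed between the wave strengths. Theorem \ref{T1} gives shifts $X_j(t)$ of the shocks for which the composite wave $\Um$ satisfies
\[
\|u-\Um\|_{L^1}=O(\ln t),\qquad \|u-\Um\|_{L^\infty}=O(t^{-1/2}\ln^2t).
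\]
Our main result, Theorem \ref{T2}, identifies the shifts:
\begin{equation}\label{law}
X_j(t)=\kappa_j\ln t+x_j+O(t^{-\gamma_0}),\qquad\gamma_0>0 .
\end{equation}
The coefficients $\kappa_j$ solve an explicit linear problem that involves only $u^r$. If $\delta_i$ denotes the strength of the $i$-th wave, then to leading order
\[
\kappa_j\approx\sum_{i\ \mathrm{rarefaction}}\frac{\delta_i}{\delta_j}\,(1-\lambda_i^2)\,\frac{l_jf''(r_i,r_i)}{\lambda_i-\lambda_j}.
\]
So convergence with constant shifts fails in general. Theorem \ref{T3} proves a time-averaged form of \eqref{law} for the barotropic Navier--Stokes equations, with a closed formula for the coefficient, which is negative.

The proof has three main steps. First, we make an energy estimate in characteristic variables. It combines Goodman's weights \cite{Go} with the shift and the Poincar\'e inequality of Kang and Vasseur \cite{KV}. The missing entropy is replaced by a weight that depends on the solution, in the spirit of the transversal interaction potential of \cite{BB} and the ghost weight of \cite{Al}. Second, we obtain $L^2$ decay by the scheme of \cite{HHWX}, with Bianchini's theorem in place of the scalar $L^1$ contraction. We then repeat the energy estimate with a different unbounded weight for each family. This shows that the perturbation is much smaller near the shocks than its total energy suggests, and it gives the uniform rate. Third, we study the antiderivative of the perturbation in the variables $x/t$ and $\ln t$. One of its components grows like $\ln t$ in each rarefaction fan. An $L^1$ estimate in which $x/t$ is the evolution variable carries this growth to the shocks. The third step uses little more than conservation, which is why it applies to the Navier--Stokes equations as well.

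\section{Preliminaries}

We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\partial=(\partial_t,\partial_x)$. Integrals without limits are taken over $x\in\R$. The positive constants $C,c$ and the constants in $O(\cdot)$ depend only on $f$. The constants $C_*,c_*,T_*$ may also depend on $u_\pm$, on the data and on fixed auxiliary parameters, but never on time.

\begin{lemma}[Interpolation and Poincar\'e inequalities]\label{ineq}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item On $\R$, we have $\|p\|\le C\|p\|_{L^1}^{2/3}\|p_x\|^{1/3}$, $\|p\|_{L^\infty}^2\le\|p\|\|p_x\|$ and $\|p_x\|_{L^4}^2\le C\|p\|_{L^\infty}\|p_{xx}\|$.
\item On an interval of length one, $\|p\|_{L^\infty}\le C\|p\|_{L^1}^{1/3}\|p'\|_{L^2}^{2/3}+C\|p\|_{L^1}$.
\item \textup{(\cite[Lemma 2.9]{KV})} If $\bar p$ is the mean of $p$ on $(0,b)$, then
$\int_0^b(p-\bar p)^2dy\le\frac12\int_0^by(b-y)p_y^2\,dy$.
\end{enumerate}
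\end{lemma}

We use the following weakened form of Bianchini's theorem. The value of $k_0$ plays no role.

\begin{lemma}[Global existence and $L^1$ stability \cite{Bi}]\label{Bianchini}
Assume \eqref{sub}. There are an integer $k_0\ge1$ and a constant $\ve_1>0$ such that \eqref{wave} has a global solution whenever the smooth data $(u,u_t)|_{t=0}=(u_0,u_1)$ satisfy
\[
\|u_0-u_*\|_{L^\infty}+\|(u_0',u_1)\|_{W^{k_0,1}}\le\ve_1 .
\]
Any two such solutions satisfy, for all $t\ge0$,
\[
\|u(t)-\hat u(t)\|_{L^1}\le C\|(u_0-\hat u_0,u_1-\hat u_1)\|_{W^{k_0,1}} .
\]
\end{lemma}

Finally, for $\Box p=p_{tt}+p_t+(\lambda p)_x-p_{xx}$ with $\lambda=\lambda(t,x)$, direct computation gives
\begin{align}
p\,\Box p&=\partial_t\big(\tfrac12p^2+pp_t\big)+\partial_x\big(\tfrac\lambda2p^2-pp_x\big)+p_x^2-p_t^2+\tfrac12\lambda_xp^2,\label{id1}\\
(p+2p_t)\Box p&=\partial_te[p]+\partial_xq[p]+Q[p]+\tfrac12\lambda_xp^2+2\lambda_xpp_t,\label{id2}
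\end{align}
where
\begin{gather*}
e[p]=\tfrac12p^2+pp_t+p_t^2+p_x^2,\qquad q[p]=\tfrac\lambda2p^2-pp_x-2p_tp_x,\\
Q[p]=(p_t+\lambda p_x)^2+(1-\lambda^2)p_x^2 .
\end{gather*}
The density $e[p]$ is comparable to $p^2+|\partial p|^2$. If $\sup|\lambda|<1$, then $Q[p]$ is comparable to $|\partial p|^2$.

\section{The decay rate toward the composite wave}

In this section we construct the composite wave and prove Theorem \ref{T1}.

\subsection{The elementary waves}

Let $\bar u_0=u_-,\bar u_1,\dots,\bar u_n=u_+$ be the constant states of $u^r$, and let $u_i^r(x/t)$ be the single wave that joins $\bar u_{i-1}$ to $\bar u_i$. Put
\[
[u]_i=\bar u_i-\bar u_{i-1},\qquad\lambda_i^-=\lambda_i(\bar u_{i-1}),\qquad\lambda_i^+=\lambda_i(\bar u_i).
\]
Let $\cC$ be the set of linearly degenerate families, $\cS$ the set of genuinely nonlinear families with $\lambda_i^->\lambda_i^+$, and $\cR$ the remaining families. The strengths are $\delta_i=|[u]_i|$ for $i\in\cC$ and $\delta_i=|\lambda_i^+-\lambda_i^-|$ otherwise. We put $\delta=\sum\delta_i$. Waves in $\cR\cup\cC$ may have zero strength.

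For $t\ge1$ we define a smooth wave $U_i$ and a function $y_i$ that increases in $x$ from $0$ to $\delta_i$. In all cases we put $m_i=\partial_xy_i\ge0$.

For $i\in\cS$, let $\sigma_i$ be the shock speed. Let $S_i$ be the profile that joins $\bar u_{i-1}$ to $\bar u_i$ and satisfies
\[
(1-\sigma_i^2)S_i'=f(S_i)-f(\bar u_{i-1})-\sigma_i(S_i-\bar u_{i-1}),\qquad\lambda_i(S_i(0))=\tfrac12(\lambda_i^-+\lambda_i^+).
\]
Given a shift $X_i(t)$, put $z_i=x-\sigma_it-X_i(t)$, $U_i=S_i(z_i)$ and $y_i=\lambda_i^--\lambda_i(U_i)$.

For $i\in\cC$, write $\lambda_i=\lambda_i^\pm$ and put
\[
\vartheta_i=\frac1{\sqrt\pi}\int_{-\infty}^{(x-\lambda_it)/\sqrt{4(1-\lambda_i^2)t}}e^{-s^2}ds,\qquad U_i=\bar u_{i-1}+\vartheta_i[u]_i,\qquad y_i=\delta_i\vartheta_i .
\]

For $i\in\cR$, fix a smooth nondecreasing $\rho$ with $\rho(s)+\rho(-s)=1$ and $\rho(s)=0$ for $s\le-1$. Put
\[
y_i=\int_{\lambda_i^-}^{\lambda_i^+}\rho\Big(\frac{x-\lambda t}{\sqrt t}\Big)d\lambda,\qquad w_i=\lambda_i^-+y_i .
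\]
Then $U_i$ is the point of the rarefaction curve through $\bar u_{i-1}$ at which $\lambda_i=w_i$.

Errors will be measured by
\[
h(t)=\min\{\delta t^{-3/4},t^{-5/4}\}+\delta\sum_{i\in\cS}\delta_ie^{-c\delta_it},
\]
with $c$ small. This function satisfies
\begin{equation}\label{h}
h\le C\delta,\qquad h\le C_*t^{-5/4},\qquad\int_1^\infty h\,dt\le C\delta^{1/2}.
\end{equation}
Below, $\partial^\alpha$ is a derivative of positive and bounded order that contains at most two time derivatives. We write $d$ for the least gap between the $\lambda_i(u_*)$, with $d=1$ if $n=1$.

\begin{lemma}[Properties of the elementary waves]\label{waves}
Suppose that $|u_\pm-u_*|$, $|\dot X_i|$ and $|\ddot X_i|$ are small.
\begin{enumerate}[label=(\arabic*)]
\item For $i\in\cS$, we have $\sigma_i=\frac12(\lambda_i^-+\lambda_i^+)+O(\delta_i^2)$ and
\begin{gather*}
2(1-\sigma_i^2)m_i=(1+O(\delta_i))\,y_i(\delta_i-y_i),\qquad m_i\le C\delta_i^2e^{-c\delta_i|z_i|},\\
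S_i'=-m_i\big(r_i(S_i)+O(\delta_i)\big),\qquad|S_i^{(k)}|\le C\delta_i^{k-1}m_i,\\
\cL(U_i)=-(\ddot X_i+\dot X_i)S_i'+(2\sigma_i\dot X_i+\dot X_i^2)S_i''.
\end{gather*}
\item For $i\in\cR$, we have $|U_i-u_i^r|\le Ct^{-1/2}$, and $U_i=u_i^r$ outside the layers $|x-\lambda_i^\pm t|\le\sqrt t$. Moreover $m_i\le1/t$,
\[
t^{|\alpha|/2}|\partial^\alpha w_i|+t\,|\partial_tw_i+w_i\partial_xw_i|\le C\min\{\delta_i,t^{-1/2}\},
\]
and $l_j(U_i)\cL(U_i)=O(|\partial w_i|^2)$ for $j\ne i$.
\item For $i\in\cC$, we have $\cL(U_i)=(1-\lambda_i^2)(\partial_t-\lambda_i\partial_x)\partial_x^2U_i$, which is parallel to $r_i$.
\item For $i\notin\cS$, we have $m_i\le C\delta t^{-1/2}$, $\|\cL(U_i)\|_{H^1}\le Ch$ and $\|\cL(U_i)\|_{W^{k_0,1}}\le C/t$.
\item For all $i$, we have $|\partial_xU_i|\le Cm_i$, $|\partial^\alpha U_i|\le C(m_i+h)$ and
\[
|\partial_ty_i+\lambda_i(u_*)m_i|\le\tfrac d4m_i+Ch .
\]
\end{enumerate}
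\end{lemma}

\begin{proof}
The profile $S_i$ is that of a viscous shock with the scalar viscosity $1-\sigma_i^2$. The estimates in (1) are the standard consequences of its center manifold reduction to the Burgers profile \cite{MP}. The formulas for $\cL(U_i)$ in (1) and (3) follow by substitution.

For (2), the symmetry of $\rho$ gives $w_i=x/t$ between the layers. A derivative $\partial^\alpha$ of the integrand in $y_i$ is $O(t^{-|\alpha|/2})$, and it vanishes unless $|\lambda-x/t|\le t^{-1/2}$. For such $\lambda$ we have $|\lambda-w_i|\le Ct^{-1/2}$, and $(\partial_t+\lambda\partial_x)$ applied to the integrand is $O(1/t)$. This gives the pointwise bounds. Writing $U_i=\Gamma(w_i)$ with $\Gamma'=r_i$, and omitting the index, we have
\[
\cL(U_i)=(w_{tt}+w_t+ww_x-w_{xx})\Gamma'+(w_t^2-w_x^2)\Gamma'' .
\]
This proves the last claim in (2). It also shows that $\cL(U_i)$ and its $x$-derivatives are $O(t^{-1}\min\{\delta,t^{-1/2}\})$ in the layers and $O(t^{-2})$ between them. The region between them is empty unless $\delta\sqrt t\ge2$. This gives (4) for $i\in\cR$, and the Gaussian formula gives it for $i\in\cC$.

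For shocks and rarefaction waves, (5) follows from (1) and (2). For a contact wave, $\partial_ty_i+\lambda_im_i=-\frac{x-\lambda_it}{2t}m_i$, and $\partial^\alpha y_i$ is $m_i$ times a polynomial in $(x-\lambda_it)/t$ and $1/t$. All these quantities are $O(\delta e^{-ct})$ where $|x-\lambda_it|\ge dt/4$.
\end{proof}

The smooth asymptotic state and the composite wave are
\begin{gather*}
\tU=u_-+\sum_{i=1}^n(U_i-\bar u_{i-1}),\qquad\Um=\tU+\sum_{i\in\cR}(u_i^r-U_i),\\
\Vm=f(\Um)-\sum_{j\in\cS}(1-\sigma_j^2)S_j'(z_j).
\end{gather*}

\begin{theorem}[Decay rate]\label{T1}
Assume \eqref{sub}, and that each field satisfies \eqref{GN} or \eqref{LD}. There is $\ve_0>0$, depending only on $f$, with the following property. If $(u_0,v_0)$ is smooth and
\begin{equation}\label{small}
\sum_\pm\Big(|u_\pm-u_*|+\big\|(1+|x|)(u_0-u_\pm,v_0-f(u_\pm))\big\|_{H^{k_0+2}(\R_\pm)}\Big)\le\ve_0,
\end{equation}
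then \eqref{JX}--\eqref{data} has a unique global smooth solution. There are $C^2$ shifts $X_j$, $j\in\cS$, such that for $t\ge2$:
\begin{enumerate}[label=(\roman*)]
\item \textup{($L^1$ bound)} $\|(u-\Um,v-\Vm)(t)\|_{L^1}\le C_*\ln t$.
\item \textup{($L^2$ decay)} $\|(u-\Um,v-\Vm)(t)\|\le C_*t^{-1/4}\ln t$.
\item \textup{($L^\infty$ decay)} $\|(u-\Um,v-\Vm)(t)\|_{L^\infty}\le C_*t^{-1/2}\ln^2t$.
\end{enumerate}
\end{theorem}

\begin{remark}
The powers of $t$ cannot be improved in general. Translating the data translates the solution, and two translates of a contact wave are at distance of order $t^{-1/4}$ in $L^2$ and $t^{-1/2}$ in $L^\infty$. Theorem \ref{T2} shows that (i) is sharp whenever a rarefaction wave is present. We do not claim that the logarithms in (ii) and (iii) are sharp.
\end{remark}

Replacing $t$ by $t+1$ changes the shifts by constants, and it changes the other waves by $O(t^{-\frac12+\frac1{2p}})$ in $L^p$. From now on we therefore prescribe the data at $t=1$. We write
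\[
\ell(t)=1+\ln t,\qquad\theta(t)=t^{-1/2}\ell(t)^2 .
\]
The solution exists by Lemma \ref{Bianchini}. Since \eqref{JX} is semilinear, the weighted norms in \eqref{small} stay finite on bounded time intervals. This justifies the integrations by parts below.

\subsection{The interaction of the waves and the characteristic variables}

Put
\[
\phi=u-\tU,\qquad\vp_j=l_j(\tU)\phi,\qquad\vp=(\vp_j)_j,\qquad\vp^{(i)}=(\vp_k)_{k\ne i},\qquad\tl_j=\lambda_j(\tU).
\]
We define the shifts by the system
\begin{equation}\label{shift}
\ddot X_j+\dot X_j=Z_j:=\frac1{\delta_j}\int m_j\vp_j\,dx,\qquad X_j(1)=\dot X_j(1)=0,\qquad j\in\cS .
\end{equation}
Its right side is bounded and Lipschitz in the shifts. We put $X_j=Z_j=0$ for $j\notin\cS$. Note that $\delta_jZ_j^2\le\int m_j\vp_j^2$. Let
\[
E=\|\vp\|_{H^2}^2+\|\vp_t\|_{H^1}^2+\sum_j\delta_j\dot X_j^2 .
\]
We fix a small $\ve>0$ that depends only on $f$, and take $\ve_0$ so small that $\delta\le\ve^4$ and $E(1)\le\ve^4$. Until Lemma \ref{uniform} we work on a time interval on which
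\begin{equation}\label{boot}
E\le\ve^2 .
\end{equation}
There $|\vp|,|Z_j|,|\dot X_j|\le\ve$ and $|\ddot X_j|\le2\ve$.

Let $\Sigma_i$ be the sector in which $\lambda_i(u_*)$ is the eigenvalue nearest to $x/t$. Outside $\Sigma_i$, a shock $U_i$ differs from its end state by $O(\delta_ie^{-c\delta_i(t+|x|)})$, and its derivatives carry a further factor $\delta_i$. For the other waves, this difference and its derivatives are $O(\delta e^{-c(t+|x|)})$. Also $\|\partial^\alpha U_i\|_{L^1\cap L^\infty}\le C\delta$. Let $\mathcal I$ be the product of $\partial^\alpha U_i$ with $\tU-U_i$ or with one of its derivatives. Considering $\Sigma_i$ and its complement separately, we get
\begin{equation}\label{inter}
\|\mathcal I\|_{L^1\cap L^\infty}\le Ch,\qquad|\mathcal I|\le C_*e^{-c_*(t+|x|)} .
\end{equation}

Let $\iota_j=1,-1,0$ for $j\in\cR,\cS,\cC$ respectively. Define
\begin{align*}
B_i&=|\vp^{(i)}|+|\partial\vp|+|\iota_i|\vp_i^2+\mathbf 1_{i\in\cS}\big(\delta_i+|Z_i|+|\dot X_i|\big)\big(|\vp_i|+|Z_i|+|\dot X_i|\big),\\
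\widehat b_j&=\sum_{i\ne j}m_iB_i+m_jB_j'+h(|\vp|+|\partial\vp|),
\end{align*}
where $B_j'=B_j$ for $j\notin\cC$ and $B_j'=|\vp^{(j)}|^2$ for $j\in\cC$. The important feature is that $\vp_i$ enters $B_i$ only with a small factor or with a derivative. Let $\Box_j$ be the operator $\Box$ with $\lambda=\tl_j$.

\begin{lemma}\label{diag}
The components satisfy
\begin{equation}\label{eqj}
\Box_j\vp_j=-Z_jm_j-n_j-R_j+b_j ,
\end{equation}
where the terms have the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $R_j$ is the sum of $\sum_{i\notin\cS}l_j(U_i)\cL(U_i)$ and terms that satisfy \eqref{inter}, and $\|R_j\|_{H^1}\le Ch$.
\item $|b_j|\le C\widehat b_j$, and
\[
|b_j|+|\partial_xb_j|\le C\sum_im_i(B_i+|\partial\vp_x|)+Ch(|\vp|+|\partial\vp|+|\partial\vp_x|).
\]
Moreover $|\partial_x\tl_j-\iota_jm_j|\le C\sum_{i\ne j}m_i+Ch$, and $(\partial_x\tl_j-\iota_jm_j)\vp_j$ obeys the same bounds as $b_j$.
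\item $|n_j|\le C|\vp||\vp_x|$ and $\|n_j\|_{H^1}\le C\|\vp\|_{L^\infty}\|\vp_x\|_{H^1}$. There is $\Pi_j=O(\vp_j^2|\vp|)$ with
\[
|\vp_jn_j-\partial_x\Pi_j|\le C|\vp_j|\big(|\vp^{(j)}||\vp_x|+\widehat b_j\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal N(U,\vp)=f(U+\phi)-f(U)-A(U)\phi$, where $\phi=\sum\vp_kr_k(U)$. With $l_j=l_j(\tU)$, equation \eqref{wave} gives
\begin{equation}\label{comm}
\begin{aligned}
\Box_j\vp_j={}&-l_j\cL(\tU)-l_j\partial_x\mathcal N(\tU,\vp)\\
&+\big(l_{j,tt}-l_{j,xx}+l_{j,t}+l_{j,x}A(\tU)\big)\phi+2l_{j,t}\phi_t-2l_{j,x}\phi_x .
\end{aligned}
\end{equation}

\emph{The residual.} We have $\cL(\tU)=\sum_i\cL(U_i)+\sum_i(A(\tU)-A(U_i))\partial_xU_i$. Define
\[
R_j=l_j(\tU)\cL(\tU)-\sum_{i\in\cS}l_j(U_i)\cL(U_i).
\]
Then (1) follows from \eqref{inter} and Lemma \ref{waves}(4). For $i\in\cS$, Lemma \ref{waves}(1) and \eqref{shift} give
\[
-l_j(U_i)\cL(U_i)=-\mathbf 1_{i=j}Z_im_i+O\big(\delta_im_i(|Z_i|+|\dot X_i|)\big).
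\]
We put the last term into $b_j$.

\emph{The linear coupling.} We also put the second line of \eqref{comm} into $b_j$. It is linear in $(\vp,\partial\vp)$, and every coefficient contains a derivative of $\tU$. In $\Sigma_i$ we replace $\tU$ by $U_i$, which changes the coefficients by $O(h)$. All of them are then $O(m_i+h)$. The coefficient of $\vp_i$ becomes
\[
\big[(\partial_t+\lambda_i\partial_x+\partial_t^2-\partial_x^2)l_j\big]r_i+2l_{j,t}r_{i,t}-2l_{j,x}r_{i,x},
\]
evaluated on $U_i$. By Lemma \ref{waves}, this is $O((\delta_i+|\dot X_i|+|\ddot X_i|)m_i)$ for a shock and $O(h)$ for a rarefaction wave. It vanishes for a contact wave, because $r_i$ and $l_jr_i$ are constant. If $i=j\in\cC$, all the coefficients vanish, because $l_j(U_j)$ is constant. The $x$-derivatives of the coefficients obey the same bounds. The claims on $\partial_x\tl_j$ follow in the same way from $\partial_x\lambda_j(U_j)=\iota_jm_j$.

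\emph{The nonlinearity.} We have $l_j\partial_x\mathcal N=n_j+l_j\mathcal N_U\tU_x$, where
\[
n_j=\sum_kn_{jk}(\tU,\vp)\partial_x\vp_k,\qquad n_{jk}(U,\vp)=l_j(U)\big(A(U+\phi)-A(U)\big)r_k(U).
\]
The first two bounds in (3) follow from this formula and Lemma \ref{ineq}(1). In general $\mathcal N_U=O(|\vp|^2)$. Let $i\in\cC$. By \eqref{LD}, both $\mathcal N$ and all the $n_{ik}$ vanish on the axis $\vp^{(i)}=0$, for every $U$. Hence
\[
\mathcal N_U=O(|\vp||\vp^{(i)}|),\qquad l_i\mathcal N_Ur_i=(l_i\mathcal N)_Ur_i=O(|\vp^{(i)}|^2).
\]
So $-l_j\mathcal N_U\tU_x$ can be put into $b_j$, and (2) is proved.

Finally let $\mathbf e_j$ be the $j$-th coordinate vector, and set
\[
\Pi_j=\int_0^{\vp_j}s\,n_{jj}(\tU,s\mathbf e_j)\,ds+\sum_{k\ne j}\vp_j\,n_{jk}(\tU,\vp_j\mathbf e_j)\,\vp_k .
\]
Since $n_{jk}(U,\vp)=n_{jk}(U,\vp_j\mathbf e_j)+O(|\vp^{(j)}|)$, we get
\[
\vp_jn_j-\partial_x\Pi_j=O(|\vp_j||\vp^{(j)}||\vp_x|)-(\Pi_j)_U\tU_x .
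\]
The last term vanishes if $j\in\cC$. Otherwise it is $O(\vp_j^2|\vp|\sum_im_i)=O(|\vp_j|\widehat b_j)$.
\end{proof}

\subsection{The uniform energy estimate}

The next lemma will be used twice, so we allow general weights. Let $\omega_j(t,x)>0$ be locally Lipschitz, with $\omega_j+|\partial\omega_j|\le C(t^2+x^2)$, and put $\omega_j^0(t)=\min_x\omega_j$. Let $K(t)$ be a $C^1$ function with
\begin{equation}\label{K}
K\ge1/\ve,\qquad KE\le\ve .
\end{equation}
Define
\begin{gather*}
\Lambda_k=\int_{-\infty}^x\big(\tfrac12\vp_k^2+\vp_k\partial_t\vp_k\big)dx',\qquad
a_j=1+\sum_{k\ne j}\sgn(k-j)\big(\ve^{-1}y_k+K\Lambda_k\big),\\
\Theta_j=\sum_{k\ne j}\big(\ve^{-1}m_k+K\vp_k^2\big).
\end{gather*}
Then $|a_j-1|+\Theta_j\le C\ve$. The energy and the dissipation are
\begin{align*}
\cE_\omega&=\sum_j\int a_j\omega_je[\vp_j]+\frac1{10}\sum_j\omega_j^0\delta_j\dot X_j^2,\\
\cD_\omega&=\sum_j\int\omega_j\big(|\partial\vp_j|^2+\Theta_j\vp_j^2+|\iota_j|m_j\vp_j^2\big)+\sum_j\omega_j^0\delta_j\dot X_j^2 .
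\end{align*}
We write $\cE_1,\cD_1$ when $\omega_j=1$ and $K=1/\ve$, and we put $D=\cD_1+\|\partial\vp_x\|^2$. From the definitions,
\begin{equation}\label{BD}
\int m_iB_i^2\le C\ve\cD_1,\qquad\|\partial\vp\|_{L^\infty}^2\le CD .
\end{equation}

\begin{lemma}[Weighted energy inequality]\label{master}
Let $\beta=\ve^{-1}h+K(D+hE^{1/2})+|K'|E$. Then
\[
\frac d{dt}\cE_\omega+c\cD_\omega\le C\beta\cE_\omega+C\sum_{k=1}^5I_k,
\]
with $c,C$ independent of $\ve$, where
\begin{align*}
I_1&=\ve^{1/2}\sum_{i\ne j}\int\omega_jm_iB_i^2+\ve^{-1/2}\sum_i\int\omega_im_iB_i^2,\\
I_2&=\ve^{-1/2}K^{-1}\sum_j\int\omega_j|\vp_x|^2,\\
I_3&=\cE_\omega^{1/2}\sum_j\big\|\omega_j^{1/2}(|R_j|+h|\vp|+h|\partial\vp|)\big\|,\\
I_4&=\sum_j\int\Big[(\partial_t\omega_j+\tl_j\partial_x\omega_j)_+\vp_j^2+|\partial\omega_j|\big(|\vp_j||\partial\vp_j|+|\partial\vp_j|^2+\vp_j^2|\vp|\big)\Big],\\
I_5&=\sum_{j\in\cS}\Big[\int(\omega_j-\omega_j^0)m_j(\vp_j^2+Z_j^2)+|\dot\omega_j^0|\dot X_j^2\Big].
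\end{align*}
\end{lemma}

\begin{proof}
\emph{Step 1: the weight $a_j$.} Apply \eqref{id1} to $\vp_k$ and integrate over $(-\infty,x)$. By Lemma \ref{diag}, the terms that are not derivatives contribute at most
\[
C\int\Big[|\partial\vp_k|^2+|\iota_k|m_k(\vp_k^2+Z_k^2)+|\vp_k|\big(\widehat b_k+|R_k|+|\vp^{(k)}||\vp_x|\big)\Big].
\]
By \eqref{BD}, this is at most $C(D+hE^{1/2})$. Hence
\begin{align*}
\partial_t\Lambda_k&=-\tfrac12\tl_k\vp_k^2+O\big(|\vp_k|D^{1/2}+\ve\vp_k^2+D+hE^{1/2}\big),\\
\partial_x\Lambda_k&=\tfrac12\vp_k^2+O\big(|\vp_k|D^{1/2}\big).
\end{align*}
We have $\sgn(k-j)(\tl_j-\tl_k)\le-d/2$, and the same holds with $\lambda_k(u_*)$ in place of $\tl_k$. Together with Lemma \ref{waves}(5), this gives
\begin{equation}\label{ghost}
\partial_ta_j+\tl_j\partial_xa_j\le-c\Theta_j+C\beta,\qquad|\partial a_j|\le C(\Theta_j+\beta).
\end{equation}

\emph{Step 2: the energy identity.} Apply \eqref{id2} to $\vp_j$, multiply by $a_j\omega_j$ and integrate:
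\begin{multline}\label{enid}
\frac d{dt}\int a_j\omega_je+\int a_j\omega_j\Big(Q+\frac{\iota_j}2m_j\vp_j^2+Z_jm_j\vp_j\Big)\\
=\int\big[(a_j\omega_j)_te+(a_j\omega_j)_x(q+\Pi_j)\big]+\int\omega_j\mathrm{Err}_j ,
\end{multline}
where
\begin{align*}
|\mathrm{Err}_j|\le{}&C(|\vp_j|+|\partial_t\vp_j|)(\widehat b_j+|R_j|)+C|\vp_j||\vp^{(j)}||\vp_x|\\
&+C|\partial_t\vp_j|\big(|\vp||\vp_x|+|\iota_j|m_j(|\vp_j|+|Z_j|)\big).
\end{align*}
The terms in which $\omega_j$ is differentiated are at most $CI_4$. By \eqref{ghost} and $\Theta_j\le C\ve$, those in which $a_j$ is differentiated are at most
\[
-c\int\omega_j\Theta_j\vp_j^2+C\ve^{1/2}\cD_\omega+C\beta\cE_\omega .
\]
For $\mathrm{Err}_j$ we use
\begin{align*}
|\vp_j|m_iB_i&\le\ve^{1/2}\Theta_j\vp_j^2+\ve^{1/2}m_iB_i^2\qquad(i\ne j),\\
|\vp_j|m_jB_j'&\le\ve^{1/2}|\iota_j|m_j\vp_j^2+\ve^{-1/2}m_jB_j^2,\\
|\vp_j||\vp^{(j)}||\vp_x|&\le\ve^{1/2}\Theta_j\vp_j^2+\ve^{-1/2}K^{-1}|\vp_x|^2 .
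\end{align*}
The terms with $\partial_t\vp_j$ are bounded in the same way, using $m_i\le C\ve^4$ and $|\vp|^2\le K^{-1}$. Therefore
\[
\int\omega_j|\mathrm{Err}_j|\le C\ve^{1/2}\cD_\omega+C(I_1+I_2+I_3+I_5).
\]

\emph{Step 3: coercivity.} For $j\notin\cS$, the second integral in \eqref{enid} has the required sign. Let $j\in\cS$. Lemma \ref{ineq}(3) in the variable $y_j$ and Lemma \ref{waves}(1) give
\[
\int m_j\vp_j^2-\delta_jZ_j^2\le(1-\sigma_j^2+C\delta)\|\partial_x\vp_j\|^2\le(1+C\delta)\int Q .
\]
We apply this to three quarters of $Q$ and use $a_j=1+O(\ve)$. The second integral in \eqref{enid} is then at least
\[
\frac15\int\omega_j\big(Q+m_j\vp_j^2\big)-CI_5 .
\]
Finally, \eqref{shift} gives $\frac d{dt}\dot X_j^2+\dot X_j^2\le Z_j^2$. We add $\frac1{10}\omega_j^0\delta_j$ times this inequality, use $\delta_jZ_j^2\le\int m_j\vp_j^2$, and sum over $j$. The lemma follows for small $\ve$.
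\end{proof}

\begin{lemma}[Derivative estimate]\label{deriv}
Let $0\le\chi(t,x)\le1$ be smooth with $|\partial\chi|\le1$, and put $\cG_\chi=\sum_j\int\chi^2e[\partial_x\vp_j]$. Then $\cG_\chi\le CD$, and
\[
\frac d{dt}\cG_\chi+c\|\chi\partial\vp_x\|^2\le C\big(\|\partial\chi\|_{L^\infty}+\|\vp\|_{L^\infty}^2+h\big)D+Ch^2+C\sum_i\int\chi^2T_i,
\]
where
\[
T_i=m_i^2(B_i^2+|\partial\vp_x|^2)+m_i|\vp_x^{(i)}|^2+|\iota_i|\big(m_i|\partial_x\vp_i|^2+m_i^2(\vp_i^2+Z_i^2)\big).
\]
\end{lemma}

\begin{proof}
The function $p=\partial_x\vp_j$ solves $\Box_jp=g_x$, where $g=\Box_j\vp_j-(\partial_x\tl_j)\vp_j$. Multiply \eqref{id2} by $\chi^2$, integrate, and integrate $\chi^2pg_x$ by parts. Young's inequality gives
\[
\frac d{dt}\int\chi^2e[p]+c\|\chi\partial p\|^2\le C\int\chi^2\big(g^2+g_x^2+|\partial_x\tl_j|p^2\big)+C\|\partial\chi\|_{L^\infty}D .
\]
Now insert the bounds of Lemma \ref{diag}.
\end{proof}

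\begin{lemma}[Uniform energy estimate]\label{uniform}
The bound \eqref{boot} holds for all $t\ge1$. There is a functional $\cE$, comparable to $E$, such that
\begin{equation}\label{basic}
\frac d{dt}\cE+cD\le Ch\cE^{1/2}+Ch^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\omega_j=1$ and $K=1/\ve$ in Lemma \ref{master}. Then $I_4=I_5=0$ and $I_3\le ChE^{1/2}$. By \eqref{BD}, $I_1+I_2\le C\ve^{1/2}\cD_1$. Also $\beta\cE_1\le C\ve D+ChE^{1/2}$. Hence
\[
\frac d{dt}\cE_1+c\cD_1\le C\ve D+ChE^{1/2}.
\]
For $\chi=1$, the right side in Lemma \ref{deriv} is at most $C\cD_1+C\ve^2D+Ch^2$. So \eqref{basic} holds for $\cE=\cE_1+c'\cG_1$, if first $c'$ and then $\ve$ are small. By \eqref{h}, it implies $E\le C(E(1)+\delta)\le\ve^2/2$. The continuity of $E$ completes the proof.
\end{proof}

\subsection{The $L^1$ estimate and the $L^2$ decay of $\phi$}

\begin{lemma}\label{L1}
For $t\ge1$,
\begin{equation}\label{L2}
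\|\phi(t)\|_{L^1}+\sum_j|X_j(t)|\le C_*\ell(t),\qquad t^2E(t)+\int_1^ts^2D\,ds\le C_*t^2\theta(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tU^0$ be $\tU$ with all the shifts equal to zero. By Lemma \ref{waves} and \eqref{inter},
\[
\|\cL(\tU^0)(s)\|_{W^{k_0,1}}\le C/s+Ch(s).
\]
Let $u^s$ be the solution of \eqref{wave} with the data $(\tU^0,\tU^0_t)$ at time $s$. These data have size $O(\ve_0)$ in the sense of Lemma \ref{Bianchini}, and they are smooth with integrable derivatives. By Taylor's formula, the Cauchy data of $u^s$ and $u^{s+\eta}$ at time $s+\eta$ differ in $W^{k_0,1}$ by $\eta\|\cL(\tU^0)(s)\|_{W^{k_0,1}}+O(\eta^2)$. We apply Lemma \ref{Bianchini} along a partition of $[1,t]$ and let the mesh tend to zero. This gives
\[
\|u^1(t)-\tU^0(t)\|_{L^1}\le C\int_1^t\|\cL(\tU^0)(s)\|_{W^{k_0,1}}ds\le C\ell .
\]
The same lemma gives $\|u-u^1\|_{L^1}\le C_*$. Hence $\|u-\tU^0\|_{L^1}\le C_*\ell$.

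Each shifted shock stays in its own sector. Therefore
\[
c_*\sum_j|X_j|-C_*\le\|\tU-\tU^0\|^2\le2\|\phi\|^2+C\|u-\tU^0\|_{L^1}\le C_*\ell .
\]
Since $\|\tU-\tU^0\|_{L^1}\le C\sum|X_j|$, the first bound in \eqref{L2} follows.

We have $\cE\le C\|\vp\|^2+CD$ and $D\le C_*$. The Nash inequality thus gives $\cE\le C_*\ell^{4/3}D^{1/3}$. By \eqref{basic}, \eqref{h} and Young's inequality,
\[
\frac d{dt}(t^2\cE)+ct^2D\le3t\cE+C_*t^{1/2}\le\frac c2t^2D+C_*t^{1/2}\ell^2 .
\]
Integration gives the second bound.
\end{proof}

\subsection{Weighted $L^2$ decay}

We now choose
\[
\omega_j=\big(\tfrac14\delta_jt+|z_j|\big)^2\quad(j\in\cS),\qquad
\omega_j=t^{3/2}+\operatorname{dist}\big(x,[\lambda_j^-t,\lambda_j^+t]\big)^2\quad(j\notin\cS),
\]
and $K=\eta_*/\theta$. By \eqref{L2}, condition \eqref{K} holds for $t\ge T_*$ if $\eta_*$ is small and $T_*$ is large. We may also assume that $|Z_j|+|\dot X_j|\le\delta_j/100$ for $t\ge T_*$.

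\begin{lemma}\label{weighted}
For $t\ge T_*$,
\[
\cE_\omega(t)+\int_t^{2t}\cD_\omega\,ds\le C_*t^2\theta(t)^2 .
\]
In particular, for all $t\ge1$,
\begin{equation}\label{fast}
\sum_i\|\vp^{(i)}\|_{H^1(\Sigma_i)}^2+\sum_{j\in\cS}\Big(\|\vp_j\|_{H^1}^2+\int_t^{2t}\dot X_j^2\,ds\Big)\le C_*\theta(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The following bounds are immediate from the definition of the weights:
\begin{equation}\label{W1}
\begin{gathered}
|\partial\omega_j|\le C\omega_j^{1/2},\qquad\omega_j\le C(t^2+\omega_k),\qquad\delta_i^2\omega_j\le C\omega_i\quad(i\in\cS),\\
\omega_j\le C(t^2+x^2)\le C\omega_k\quad\text{outside }\Sigma_k .
\end{gathered}
\end{equation}
We claim also that
\begin{equation}\label{W2}
\partial_t\omega_j+\tl_j\partial_x\omega_j\le C\delta\,\omega_j/t+C_*t^{1/2}+\mathbf 1_{j\in\cS}\,C_*t\,m_j .
\end{equation}
Outside $\Sigma_j$ this holds because $\omega_j\ge ct^2$ and $\tl_j$ differs from the speeds of the $j$-th wave by $O(\delta)$. In $\Sigma_j$ we may replace $\tl_j$ by $\lambda_j(U_j)$, with an exponentially small error. If $j\notin\cS$, then $\lambda_j(U_j)\in[\lambda_j^-,\lambda_j^+]$, so the distance term gives a nonpositive contribution. If $j\in\cS$, the left side of \eqref{W2} equals
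\[
2\omega_j^{1/2}\big(\tfrac14\delta_j+\sgn(z_j)(\tl_j-\sigma_j-\dot X_j)\big).
\]
This is negative for $|z_j|\ge C_*$, where $\sgn(z_j)(\lambda_j(U_j)-\sigma_j)\le-\delta_j/3$. For $|z_j|\le C_*$ we have $m_j\ge c_*$. This proves \eqref{W2}.

Put $\mathcal B=t^2\theta D+t\theta^2$. We estimate $I_1,\dots,I_5$ in turn.

In $I_1$, the integral of $\omega_jm_iB_i^2$ outside $\Sigma_i$ is exponentially small. In $\Sigma_i$ we have $\omega_j\le C\omega_k$ for every $k\ne i$. Also $\int(\omega_i-\omega_i^0)m_i\le C_*t$ for $i\in\cS$. As in \eqref{BD}, it follows that
\[
\int\omega_im_iB_i^2\le C\ve\cD_\omega+C_*\mathcal B .
\]
For $j\ne i$, the same argument covers the terms of $B_i$ that contain $\vp^{(i)}$ or its derivatives. For the remaining terms, \eqref{W1} gives
\begin{align*}
\omega_jm_i\vp_i^4&\le CE(t^2+\omega_i)m_i\vp_i^2&&(i\notin\cC),\\
\omega_jm_i|\partial\vp_i|^2&\le C(t^{3/2}+\omega_i)|\partial\vp_i|^2&&(\text{all }i),\\
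\omega_j\delta_i^2m_i(\vp_i^2+Z_i^2+\dot X_i^2)&\le C\omega_im_i(\vp_i^2+Z_i^2+\dot X_i^2)&&(i\in\cS).
\end{align*}
In the second line we used $m_i\le C\delta_i^2$ for shocks and $m_i\le Ct^{-1/2}$ otherwise. Thus $\int\omega_jm_iB_i^2\le C\cD_\omega+C_*\mathcal B$. In $I_2$ we use $\omega_j\le C(t^2+\omega_k)$. We obtain
\[
I_1+I_2\le C\ve^{1/2}\cD_\omega+C_*\mathcal B .
\]

Next, $\|\omega_j^{1/2}R_j\|\le C_*t^{-1/2}$. Indeed, by Lemma \ref{waves}, the $j$-th wave contributes $O(t^{3/4}t^{-5/4})$, any other rarefaction wave contributes $O(t\cdot t^{-3/2})$, and any other contact wave contributes nothing. Hence, for each $\eta>0$,
\[
I_3\le\cE_\omega^{1/2}\big(C_*t^{-1/2}+ChtE^{1/2}+Ch\cE_\omega^{1/2}\big)\le(\eta/t+Ch)\cE_\omega+C_*\mathcal B .
\]
By \eqref{W1}, \eqref{W2} and $\|\vp\|_{L^4}^4\le E^2$,
\[
I_4\le\frac{C\delta+\eta}t\cE_\omega+\eta\cD_\omega+C_*\big(t^{1/2}E+tD+tE^2\big),
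\]
and the last term is at most $C_*\mathcal B$. For $j\in\cS$ we have $\omega_j-\omega_j^0\le Ct(1+z_j^2)$ and $\vp_j^2\le C_*(1+|z_j|)D$. So $I_5\le C_*tD$.

For small $\eta$, Lemma \ref{master} now gives
\[
\frac d{dt}\cE_\omega+c\cD_\omega\le C\Big(\beta+\frac{\delta+\eta}t\Big)\cE_\omega+C_*\mathcal B .
\]
By \eqref{L2}, we have $\int_s^{2s}\beta\,dt\le C_*(\eta_*+s^{-1/4})$, with a constant independent of $\eta_*$. We may thus assume that the coefficient of $\cE_\omega$ has integral at most $\frac12\ln2$ over $[s,2s]$, for all $s\ge T_*$. Also $\int_s^{2s}\mathcal B\,dt\le C_*s\ell(s)^4$. Gronwall's inequality yields
\[
\cE_\omega(t)+c\int_s^t\cD_\omega\le\sqrt2\,\cE_\omega(s)+C_*s\ell(s)^4,\qquad s\le t\le2s .
\]
Since $\sqrt2<2$ and $t\ell^4=t^2\theta^2$, iteration over dyadic times proves the first claim. The weights that correspond to the terms of \eqref{fast} are at least $c_*t^2$, which gives the second.
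\end{proof}

\subsection{$L^\infty$ decay}

\begin{lemma}\label{Linf}
For $t\ge1$, we have $\|\vp(t)\|_{L^\infty}+\sum_j|\dot X_j(t)|\le C_*\theta(t)$.
\end{lemma}

\begin{proof}
Take a cutoff $\chi=\chi(x/t)$ that vanishes near each $\sigma_j$ and equals $1$ outside the sectors $\Sigma_j$, $j\in\cS$. By \eqref{fast},
\begin{equation}\label{near}
\|(1-\chi)\vp\|_{L^\infty}\le C_*\theta .
\end{equation}
We apply Lemma \ref{deriv} for large $t$. For $i\in\cS$, the integral $\int\chi^2T_i$ is exponentially small. For $i\in\cR$, it is at most $CD/t$, because $m_i\le1/t$. For $i\in\cC$,
\[
T_i\le Ct^{-1}\big(|\partial\vp|^2+|\partial\vp_x|^2\big)+Ct^{-1/2}\big(m_i|\vp^{(i)}|^2+|\vp_x^{(i)}|^2\big).
\]
In $\Sigma_i$ the weights of $\vp^{(i)}$ are at least $ct^2$, and the integral of $T_i$ outside $\Sigma_i$ is exponentially small. Hence
\[
\frac d{dt}\cG_\chi\le C_*\big[(t^{-1}+\|\vp\|_{L^\infty}^2)D+t^{-5/2}\cD_\omega+t^{-5/2}\big].
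\]
Let $\mathcal M(t)=\sup_{1\le s\le t}\|\vp(s)\|_{L^\infty}/\theta(s)$. Integrate over $[s,t]$ and average over $s\in[t/2,t]$. Using $\cG_\chi\le CD$, \eqref{L2} and Lemma \ref{weighted}, we get $\cG_\chi\le C_*(1+\mathcal M^2)\theta^3$. Therefore
\[
\|\chi\vp\|_{L^\infty}^4\le C_*E(\cG_\chi+t^{-2}E)\le C_*(1+\mathcal M^2)\theta^4 .
\]
With \eqref{near}, this gives $\mathcal M^4\le C_*(1+\mathcal M^2)$, so $\mathcal M$ is bounded. The bound on $\dot X_j$ follows from \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{waves}(2), $\|\tU-\Um\|_{L^p}\le Ct^{-\frac12+\frac1{2p}}$. So Lemmas \ref{L1} and \ref{Linf} give the estimates for $u$. For $v$, put $\widetilde V=f(\tU)-\sum_{j\in\cS}(1-\sigma_j^2)\partial_xU_j$ and $\psi=v-\widetilde V$. Then
\[
(\partial_t\pm\partial_x+1)(\psi\pm\phi)=f(u)-f(\tU)\pm\phi-g_\pm,
\]
where $g_\pm=(\partial_t\pm\partial_x)(\widetilde V\pm\tU)+\widetilde V-f(\tU)$. An unshifted shock is an exact solution of \eqref{JX}. Up to terms that satisfy \eqref{inter}, we thus have
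\[
|g_\pm|\le C\sum_{j\in\cS}|\dot X_j|m_j+C\sum_{i\notin\cS}|\partial U_i| .
\]
So the right side of the equation obeys the bounds (i)--(iii). Integration along the characteristics, against the kernel $e^{-(t-s)}$, gives the same bounds for $\psi$.
\end{proof}

\section{The logarithmic drift of the shocks}

In this section we prove Theorem \ref{T2}. We use the variables $\xi=x/t$ and $\tau=\ln t$. For a vector function $H$, we write $H_k=l_k(u^r(\xi))H$. The intervals $(\lambda_i^-,\lambda_i^+)$, $i\in\cR$, are called the fans.

\subsection{The drift coefficients}

The lines $\xi=\sigma_j$ ($j\in\cS$) and $\xi=\lambda_i^\pm$ ($i\notin\cS$) cut the half plane $\tau\ge0$ into strips. We call $H(\tau,\xi)$ \emph{admissible with shifts $Y_j(\tau)$} if it has the following three properties:
\begin{itemize}
\item it is continuous and in $W^{1,1}_{\mathrm{loc}}$ on each closed strip;
\item it jumps by $-Y_j[u]_j$ across $\xi=\sigma_j$;
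\item it jumps by a multiple of $r_i$ across $\xi=\lambda_i^\pm$, $i\notin\cS$.
\end{itemize}
Let $\Psi(\xi)$ be zero outside the fans, and smooth and $O(1)$ on each closed fan. For \eqref{JX} we take
\begin{equation}\label{Psi}
\Psi(\xi)=(1-\xi^2)\frac{du^r}{d\xi}\quad\text{in the fans}.
\end{equation}
Thus $-\Psi/t$ is the Chapman--Enskog correction to the flux in a rarefaction wave.

\begin{lemma}\label{P}
For small $\delta$, there are unique numbers $\kappa_j$, $j\in\cS$, and a unique function $P(\xi)$, admissible with shifts $\kappa_j$, such that $P=0$ for large $|\xi|$ and
\begin{equation}\label{Peq}
(A(u^r)-\xi)P'=0\ \text{ in the strips},\qquad P_i=\Psi_i\ \text{ in the $i$-th fan}.
\end{equation}
With $\delta_{\cR}=\sum_{i\in\cR}\delta_i$, we have
\begin{equation}\label{kappa}
\delta_j\kappa_j=\sum_{i\in\cR}\int_{\lambda_i^-}^{\lambda_i^+}\Psi_i\,\frac{l_jf''(r_i,r_i)}{\lambda_i-\lambda_j}\,d\xi+O(\delta\,\delta_{\cR}).
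\end{equation}
\end{lemma}

\begin{proof}
Outside the fans, $P$ is constant in each strip. In the $i$-th fan, \eqref{Peq} is the linear system
\[
P_k'=-\Psi_i\,l_k(\nabla r_i\cdot r_i)+\sum_{m\ne i}(l_k'r_m)P_m,\qquad k\ne i .
\]
Put $\alpha_j=\delta_j\kappa_j$ for $j\in\cS$. For $i\notin\cS$, let $\alpha_i$ be the total increment of $P_i$ across the $i$-th wave, including its jumps. Given $\alpha\in\R^n$, the function $P$ is determined from left to right, starting from $P=0$. Between the waves it is $O(|\alpha|+\delta_\cR)$. Since $[u]_j=-\delta_jr_j+O(\delta_j^2)$ for $j\in\cS$, adding the increments gives
\[
P_k(+\infty)=\alpha_k-\sum_{i\in\cR,\ i\ne k}\int_{\lambda_i^-}^{\lambda_i^+}\Psi_i\,l_k(\nabla r_i\cdot r_i)\,d\xi+O\big(\delta(|\alpha|+\delta_\cR)\big).
\]
The left side is affine in $\alpha$. So $P(+\infty)=0$ has exactly one solution, and this solution is $O(\delta_\cR)$. Finally, differentiating $Ar_i=\lambda_ir_i$ along $r_i$ gives $(\lambda_i-\lambda_j)l_j(\nabla r_i\cdot r_i)=l_jf''(r_i,r_i)$.
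\end{proof}

\begin{theorem}[Logarithmic drift]\label{T2}
Under the assumptions of Theorem \ref{T1}, let $\kappa_j$ be given by Lemma \ref{P} and \eqref{Psi}. There are constants $x_j\in\R$, and a number $\gamma_0>0$ depending on $u_\pm$, such that for $t\ge2$:
\begin{enumerate}[label=(\roman*)]
\item \textup{(Shock location)} $|X_j(t)-\kappa_j\ln t-x_j|\le C_*t^{-\gamma_0}$ for every $j\in\cS$.
\item \textup{(Asymptotic state)} If $\Um,\Vm$ are formed with the shifts $\kappa_j\ln t+x_j$, then
\[
\|(u-\Um,v-\Vm)(t)\|_{L^\infty}\le C_*t^{-\gamma_0}.
\]
\item \textup{($L^1$ lower bound)} If $\delta_\cR>0$, then $\|(u-\Um)(t)\|_{L^1}\ge c\ln t-C_*$.
\end{enumerate}
\end{theorem}

\begin{remark}
The numbers $\kappa_j$ depend only on $f$ and $u_\pm$. They vanish if there is no rarefaction wave. Suppose that there is exactly one, of family $i$, and that $l_jf''(r_i,r_i)\ne0$ at $u_*$. Then \eqref{kappa} shows that $|\kappa_j|$ is comparable to $\delta_i/\delta_j$. So the coefficient need not be small even though the waves are weak.
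\end{remark}

\subsection{The sideways $L^1$ estimate}

Let $L=1+\max_{i,\xi}|\lambda_i(u^r(\xi))|$, and regard $\Sigma_k$ as an interval in $\xi$. Put $\Omega_k=[-L,L]$ for $k\in\cS$, and $\Omega_k=[-L,L]\setminus\Sigma_k$ otherwise.

\begin{lemma}\label{side}
For small $\delta$, there is $\gamma\in(0,\frac16]$, depending on $u_\pm$, with the following property. Let $H$ be admissible with shifts $Y_j$, and let $H_\tau+(A(u^r)-\xi)H_\xi=G$ in the strips. Then, for every $\tau_1>0$,
\[
\sum_{j\in\cS}\int_0^{\tau_1}e^{\gamma\tau}|Y_j|\,d\tau\le C_*\mathcal A,
\]
where
\begin{multline*}
\mathcal A=\|H(0)\|_{L^1(-L,L)}\\
+\int_0^{\tau_1}e^{\gamma\tau}\Big(\sum_\pm|H(\tau,\pm L)|+\sum_k\|G_k\|_{L^1(\Omega_k)}+\sum_{i\in\cR}\|H_i\|_{L^1(\lambda_i^-,\lambda_i^+)}\Big)d\tau .
\end{multline*}
\end{lemma}

\begin{proof}
Put $N_k(\xi)=\int_0^{\tau_1}e^{\gamma\tau}|H_k|\,d\tau$ and $N=\max_k\sup_{\Omega_k}N_k<\infty$. On $\Omega_k$ we have $|\lambda_k-\xi|\ge c_*$. The sign of $\lambda_k-\xi$ is positive to the left of the $k$-th wave and negative to its right. For a shock, this is Lax's entropy condition. We choose $\gamma=\min\{\frac16,c_*/(2L)\}$.

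The $k$-th component satisfies $\partial_\tau H_k+(\lambda_k-\xi)(\partial_\xi H_k-l_k'H)=G_k$. Multiply by $e^{\gamma\tau}\sgn H_k$, integrate in $\tau$, and discard the nonnegative term at $\tau_1$:
\begin{multline*}
\sgn(\lambda_k-\xi)N_k'\le\frac{N_k}{2L}+C\sum_{i\in\cR}\mathbf 1_{(\lambda_i^-,\lambda_i^+)}(N+N_i)\\
+C_*\Big(|H_k(0,\xi)|+\int_0^{\tau_1}e^{\gamma\tau}|G_k|\,d\tau\Big).
\end{multline*}

Consider next the jumps of $H_k$ at a wave of family $i\ne k$. There is no jump at the edges of a fan. At a contact wave, the values of $l_k$ on both sides annihilate the constant vector $r_i$, so the jump is $O(\delta\sum_{m\ne i}|H_m|)$. At a shock, let $H^\pm$ be the two traces. Then
\begin{equation}\label{trace}
\delta_i|Y_i|\le C(|H^+|+|H^-|).
\end{equation}
Since $l_k[u]_i=O(\delta_i^2)$, the jump of $H_k$ is $O(\delta(|H^+|+|H^-|))$. In every case $N_k$ jumps by at most $C\delta N$.

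Now integrate the inequality for $N_k$ from $\xi=-L$ and from $\xi=L$ toward the $k$-th wave. The fans have total length at most $\delta$, and the Gronwall factor is at most $e$. We get $N\le C\delta N+C_*\mathcal A$. Hence $N\le C_*\mathcal A$, and \eqref{trace} completes the proof.
\end{proof}

\subsection{The antiderivative}\label{anti}

This subsection uses only the conservation law $u_t+v_x=0$ and the integrability of the initial perturbation. Put
\[
\Delta_i=U_i-u_i^r,\qquad\zeta=u-u^r-\sum_{j\in\cS}\Delta_j .
\]
For $j\in\cS$ we have $\partial_t\Delta_j=-\sigma_j\partial_x\Delta_j-\dot X_j\partial_xU_j$. So there is a potential $M$ with $M(1,-\infty)=0$ and
\[
M_x=\zeta,\qquad M_t=f(u^r)-v+\sum_{j\in\cS}\big[\sigma_j\Delta_j+\dot X_j(U_j-\bar u_{j-1})\big].
\]
The function
\[
\Phi=M-\sum_{j\in\cS}X_j\,(u_j^r-\bar u_{j-1})
\]
is admissible with shifts $X_j$. Put $J=v-f(u)$, and $J_j=\sigma_j\Delta_j-f(U_j)+f(u_j^r)$ for $j\in\cS$. Away from the shock lines, $\Phi_t+A(u^r)\Phi_x=F$, where
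\begin{equation}\label{F}
\begin{aligned}
F&=-J+\sum_{j\in\cS}(J_j+\dot X_j\Delta_j)-\mathcal Q,\\
\mathcal Q&=f(u)-f(u^r)-\sum_{j\in\cS}\big(f(U_j)-f(u_j^r)\big)-A(u^r)\zeta .
\end{aligned}
\end{equation}
In the new variables, this reads
\begin{equation}\label{Phi}
\Phi_\tau+(A(u^r)-\xi)\Phi_\xi=tF .
\end{equation}
The $L^1$ norm of $tF$ in $\xi$ equals that of $F$ in $x$. In the $i$-th fan we have $\lambda_i=\xi$, so
\begin{equation}\label{fan}
\partial_\tau(\Phi-\tau P)_i=(tF-\Psi)_i .
\end{equation}
This identity is the origin of the logarithm.

Let $\Phi_\pm=\Phi(1,\pm\infty)$. We claim that
\begin{multline}\label{far}
\frac1T\int_T^{2T}|\Phi(t,\pm Lt)-\Phi_\pm|\,dt\\
\le C\sup_{\pm x\ge T}|\Phi(1,x)-\Phi_\pm|+\frac CT\int_1^{2T}\|F(s)\|_{L^1(Ls\le|x|\le4LT)}\,ds .
\end{multline}
Indeed, $u^r$ is constant for $x\ge Lt$. Integrate the equation for $\Phi_k$ along $x(s)=Lt-\lambda_k(t-s)$, $1\le s\le t$. On this line $\max\{Ls,T\}\le x(s)\le4LT$ and $\partial x(s)/\partial t\ge1$. Averaging in $t$ gives \eqref{far}. The argument on the left side is the same.

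\subsection{The estimate of the source and the location of the shocks}

We return to \eqref{JX}, for which $J_j=-(1-\sigma_j^2)\partial_xU_j$. Put
\begin{gather*}
J_i=-(1-\lambda_i(U_i)^2)\partial_xU_i\quad(i\notin\cS),\qquad\tJ=\sum_{i=1}^nJ_i,\\
\tF=F-\frac1t\Psi+\sum_{i\in\cC}\mathbf 1_{\Sigma_i}J_i .
\end{gather*}

\begin{lemma}\label{source}
For $T\ge1$, we have $\displaystyle\frac1T\int_1^{2T}\|\tF(t)\|_{L^1(|x|\le4LT)}\,dt\le C_*T^{-1/5}$.
\end{lemma}

\begin{proof}
By \eqref{F}, up to exponentially small terms,
\[
\tF=-(J-\tJ)-\Big(\sum_{i\in\cR}J_i+\frac1t\Psi\Big)+\sum_{j\in\cS}\dot X_j\Delta_j-\mathcal Q .
\]
The second term is $O(1/t)$ and is supported in the layers of Lemma \ref{waves}(2). Its $L^1$ norm is $O(t^{-1/2})$. For $j\in\cS$ we have $\|\Delta_j\|_{L^1}\le C_*\ell$. So the third term has $L^1$ norm at most $C_*\theta\ell$.

In $\Sigma_i$ we have $u=U_i+\phi$, up to an exponentially small error, and $u^r=u_i^r$. With the same error,
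\[
|\mathcal Q|\le C|\phi|^2+C\begin{cases}|\Delta_i||\phi|,&i\in\cS,\\|\Delta_i|^2,&i\in\cR,\\|\Delta_i||\vp^{(i)}|,&i\in\cC .\end{cases}
\]
In the last case we used $f(U_i)-f(u_i^r)=A(u_i^r)\Delta_i$ and $(A(U_i)-A(u_i^r))r_i=0$. We have $\|\Delta_i\|\le Ct^{-1/4}$ for $i\in\cR$ and $\|\Delta_i\|\le Ct^{1/4}$ for $i\in\cC$. So \eqref{L2}, \eqref{fast} and Lemma \ref{Linf} give $\|\mathcal Q\|_{L^1}\le C_*t^{1/4}\theta$.

It remains to estimate $J-\tJ$. By \eqref{JX},
\[
J_t+J+u_x+A(u)u_t=0 .
\]
If $(u,J)$ is replaced by $(U_i,J_i)$, the left side is $O(|\dot X_i|m_i)$ for a shock, by the profile equation. It is $O(t^{-3/4})$ in $L^2$ for the other waves. Moreover,
\[
\Big\|u_x+A(u)u_t-\sum_i\big(\partial_xU_i+A(U_i)\partial_tU_i\big)\Big\|^2\le C_*(D+E/t+h^2).
\]
Hence $g=\|J-\tJ\|^2$ satisfies $g'+g\le C_*(D+\theta/t)$. We multiply by $t^2$ and use \eqref{L2} to get $\int_s^{2s}g\,dt\le C_*\theta(s)$. The Cauchy--Schwarz inequality on dyadic intervals now gives
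\[
\frac1T\int_1^{2T}\|J-\tJ\|_{L^1(|x|\le4LT)}\,dt\le CT^{-1/2}\int_1^{2T}g^{1/2}dt\le C_*T^{-1/4}\ell(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $0\le s\le1$, put
\[
H(\tau,\xi)=\Phi(\tau+s,\xi)-\Phi(\tau,\xi)-sP(\xi),\qquad Y_j(\tau)=X_j(e^{\tau+s})-X_j(e^\tau)-\kappa_js .
\]
Then $H$ is admissible with shifts $Y_j$. By \eqref{Phi} and \eqref{Peq}, its source is $G=(tF)(\tau+s)-(tF)(\tau)$. The term $\Psi$ cancels in this difference. For $i\in\cC$, the term $\mathbf 1_{\Sigma_i}J_i$ is parallel to $r_i$ and vanishes on $\Omega_i$. So only $\tF$ contributes to $\|G_k\|_{L^1(\Omega_k)}$.

By \eqref{fan}, in the $i$-th fan we have $H_i(\tau)=\int_\tau^{\tau+s}(t\tF)_i\,d\tau'$. By \eqref{small}, the first term on the right of \eqref{far} is at most $C_*T^{-1/2}$. Lemma \ref{source} therefore shows that the bracket in $\mathcal A$ has integral at most $C_*e^{-\tau/5}$ over $[\tau,\tau+1]$. Since $\gamma\le\frac16$, Lemma \ref{side} gives
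\[
\int_0^\infty e^{\gamma\tau}|Y_j|\,d\tau\le C_*,
\]
uniformly in $s$. By \eqref{fast}, $\int_\tau^{\tau+1}|Y_j'|^2\le C_*t\theta^2=C_*(1+\tau)^4$. Lemma \ref{ineq}(2) now gives $|Y_j(\tau)|\le C_*e^{-\gamma\tau/4}$. These are the increments of $X_j(e^\tau)-\kappa_j\tau$ over intervals of length at most one. Summing them proves (i) with $\gamma_0=\gamma/4$. Statement (ii) follows from (i) and Theorem \ref{T1}.

For (iii), take $i\in\cR$ with $\delta_i>0$. By \eqref{fan} and Lemma \ref{source}, the function $\Phi_i-(1-\xi^2)\tau$ stays bounded in $L^1(\lambda_i^-,\lambda_i^+)$. By (i) and \eqref{kappa}, $|M-\Phi|\le C\delta\tau+C_*$. Hence $|M(t,x)|\ge c\ln t-C_*$ at some point $x$ of the fan. On the other hand,
\[
M(t,x)=\int_{-\infty}^x\Big(u-\Um+\sum_{k\in\cC}\Delta_k\Big)dx' .
\]
Each $\Delta_k$ is odd about $\lambda_kt$, so its contribution is exponentially small. This proves (iii).
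\end{proof}

\section{The Navier--Stokes case}

In this section we apply Lemmas \ref{P} and \ref{side}, whose proofs do not use the sub-characteristic condition, to
\begin{equation}\label{NS}
\sv_t-\su_x=0,\qquad\su_t+p(\sv)_x=(\su_x/\sv)_x,\qquad p(\sv)=\sv^{-\mathsf g},\quad\mathsf g>1 .
\end{equation}
Here $\sv$ is the specific volume and $\su$ is the velocity. We put $u=(\sv,\su)$, $f(u)=(-\su,p(\sv))$ and $a(\sv)=\sqrt{-p'(\sv)}$. The characteristic speeds are $\mp a$.

\subsection{The composite wave}

Let $u^r$ consist of a $1$-rarefaction wave from $u_-$ to $u_m$ and a $2$-shock of speed $\sigma>0$ from $u_m$ to $u_+$, so that $\sv_-<\sv_m<\sv_+$. Let $S$ be the shock profile of \eqref{NS}, and put
\[
U_2=(\sv^S,\su^S)=S(x-\sigma t-X(t)).
\]
Let $U_1=(\sv^R,\su^R)$ be the point of the rarefaction curve at which $\lambda_1=w(t,x)$, where
\[
w_t+ww_x=0,\qquad w(0,x)=w_0(x)=\tfrac12(\lambda_1^++\lambda_1^-)+\tfrac12(\lambda_1^+-\lambda_1^-)\tanh x .
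\]
Put $\tU=(\widetilde\sv,\widetilde\su)=U_1+U_2-u_m$. As before, the data $u_0$ are given at $t=1$.

\begin{lemma}[Uniform energy estimate {\cite[Theorem 1.1 and Proposition 3.2]{KVW}}]\label{KVW}
Fix $u_+$. Suppose that $\sv_+-\sv_-$ and $\sum_\pm\|u_0-u_\pm\|_{L^2(\R_\pm)}+\|u_0'\|$ are small. Then \eqref{NS} has a global solution. There is an absolutely continuous shift $X$ such that $\|u-\tU\|_{L^\infty}\to0$, $\dot X\to0$, and
\[
\sup_{t\ge1}\|u-\tU\|_{H^1}^2+\int_1^\infty\Big(\dot X^2+\|(\su-\widetilde\su)_x\|^2+\int(|\su_x^R|+|\sv_x^S|)|\sv-\widetilde\sv|^2dx\Big)dt<\infty .
\]
\end{lemma}

\begin{theorem}[Navier--Stokes case]\label{T3}
In the setting of Lemma \ref{KVW}, with sufficiently weak waves, assume in addition that $u_0-u_\pm\in L^1(\R_\pm)$. Let
\begin{equation}\label{kNS}
\kappa=-\frac{\sqrt{a(\sv_m)}}{2(\sv_+-\sv_m)(a(\sv_m)+\sigma)}\int_{\sv_-}^{\sv_m}\frac{d\sv}{\sv\sqrt{a(\sv)}}<0 .
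\end{equation}
Then, for $T\ge2$,
\[
\frac1T\int_T^{2T}|X(t)-\kappa\ln t|\,dt\le C_*\sqrt{\ln T}.
\]
In particular $X$ is unbounded, and there is no constant $x_0$ such that
\[
u(t,x)-u_1^r(x/t)-S(x-\sigma t-x_0)+u_m\to0\quad\text{uniformly as }t\to\infty .
\]
\end{theorem}

\subsection{The drift of the shock}

\begin{proof}[Proof of Theorem \ref{T3}]
The system has the form $u_t+v_x=0$, with $v=f(u)+J$ and $J=(0,-\su_x/\sv)$. So Section \ref{anti} applies. Let $J_1,J_2$ be the same expression as $J$, formed with $U_1,U_2$. By the profile equation, this $J_2$ agrees with the one in \eqref{F}. Put $\tJ=J_1+J_2$, take $\Psi=(0,\su^r_\xi/\sv^r)$ in the fan, and put $\tF=F-\Psi/t$. Then
\[
\tF=-(J-\tJ)-(J_1+\Psi/t)+\dot X\Delta_2-\mathcal Q .
\]

\emph{Step 1: the coefficient.} Problem \eqref{Peq} does not depend on the normalization of the eigenvectors. We use $r_{1,2}=(1,\pm a)$ and $l_{1,2}=\frac12(1,\pm1/a)$. In the fan, $a=-\xi$ and $\su^r_\xi=a\sv^r_\xi$. Hence
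\[
P_1=\frac{\sv_\xi^r}{2\sv^r},\qquad P_2'=l_2'P=\frac{P_2-P_1}{2a},\qquad(\sqrt a\,P_2)'=-\frac{\sv^r_\xi}{4\sv^r\sqrt a}.
\]
At the left edge of the fan, $P_2=0$. Between the fan and the shock,
\[
P=\kappa_2[u]_2=\kappa_2(\sv_+-\sv_m)(1,-\sigma).
\]
So $P_2=\frac12\kappa_2(\sv_+-\sv_m)(1+\sigma/a(\sv_m))$ at the right edge. Integration across the fan gives $\kappa_2=\kappa$.

\emph{Step 2: the smooth rarefaction wave.} Put $w^r=\lambda_1(u_1^r)$. We have $w=w_0(y)$ and $w_x=w_0'(y)/(1+tw_0'(y))\le1/t$, where $x=y+tw_0(y)$. Treating $|y|\le\ell$ and $|y|>\ell$ separately gives $|w-w^r|\le C\ell/t$. The difference $w-w^r$ decays exponentially with the distance from the fan, so $\|\Delta_1\|^2\le C\ell^2/t$.

The functions $w_x$ and $w_x^r$ have the same integral, and $w_x\le w_x^r$ in the fan. Thus $\|w_x-w_x^r\|_{L^1}\le4\|w-w^r\|_{L^\infty}$. It follows that $\|J_1+\Psi/t\|_{L^1}\le C\ell/t$.

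Moreover $w_x\ge c_*/t$ in the fan. This is clear for $|y|\le1$. If $y\ge1$ and $x\le\lambda_1^+t$, then $tw_0'(y)\ge ct(\lambda_1^+-w_0(y))\ge cy\ge c$. The case $y\le-1$ is symmetric.

\emph{Step 3: the source.} Lemma \ref{KVW} gives
\begin{equation}\label{NSint}
\int_1^\infty\Big(\dot X^2+\|J-\tJ\|^2+\frac1t\int_{\lambda_1^-t}^{\lambda_1^+t}|\sv-\widetilde\sv|^2dx\Big)dt<\infty,\qquad|X(t)|\le C_*\sqrt t .
\end{equation}
Up to exponentially small terms,
\[
|\mathcal Q|\le C\big(|\sv-\widetilde\sv|^2+|\Delta_1|^2+|\Delta_2||\sv-\widetilde\sv|\big).
\]
Here $\|\Delta_2\|_{L^1}+\|\Delta_2\|^2\le C_*(1+|X|)$. Hence
\begin{equation}\label{NSsource}
\|F\|_{L^1(|x|\le Lt)}\le C_*\big(1+|X|^{1/2}+\sqrt t\,|\dot X|+\sqrt t\,\|J-\tJ\|\big).
\end{equation}
By \eqref{NSint}, the last two terms have bounded integrals over unit intervals in $\tau$.

The function $\Delta_2$ is exponentially small for $|x|\ge Lt$ and in the fan. In the first region, \eqref{NSint} and the $L^1$ assumption show that the right side of \eqref{far} is bounded. In the fan, \eqref{fan}, Step 2 and \eqref{NSint} give
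\[
\|(\Phi-\tau P)_1\|_{L^1(\lambda_1^-,\lambda_1^+)}\le C_*+C\int_1^ts^{-1/2}\|J-\tJ\|\,ds\le C_*(1+\sqrt\tau).
\]

\emph{Step 4: conclusion.} Apply Lemma \ref{side} with $H=\Phi-\tau P$, $G=tF-P$ and $Y=X-\kappa\tau$. In \eqref{NSsource} we use $|X|^{1/2}\le|Y|^{1/2}+C_*\sqrt\tau$. We obtain
\[
\int_0^{\tau_1}e^{\gamma\tau}|Y|\,d\tau\le C_*e^{\gamma\tau_1}(1+\sqrt{\tau_1})+C_*\int_0^{\tau_1}e^{\gamma\tau}|Y|^{1/2}d\tau .
\]
Young's inequality absorbs the last term. Taking $\tau_1=\ln(2T)$ and keeping only $\tau\ge\ln T$ proves the estimate.

Finally, suppose that uniform convergence held with a constant shift $x_0$. By Lemma \ref{KVW} and Step 2, $S(\cdot-X(t))-S(\cdot-x_0)$ would tend to zero uniformly. This forces $X(t)\to x_0$, which contradicts $\kappa\ne0$.
\end{proof}

\begin{remark}
For \eqref{JX} with the same flux and $a<1$, the computation of Step 1 applies with $P_1=(1-a^2)\sv^r_\xi$. The coefficient in Theorem \ref{T2} is then given by \eqref{kNS}, with the factor $1/\sv$ in the integral replaced by $2(1-a(\sv)^2)$. In both models the shock falls behind its inviscid position. For \eqref{NS} we have proved the law only in time average, because we have no substitute for Lemma \ref{Bianchini}.
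\end{remark}

\end{document}
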